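# The sharp cost of a potential for waves under the geometric control condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal growth, under the geometric control condition, of the observability constant of $\partial_t^2-\Delta+V(x)$ as $\|V\|_\infty\to\infty$. The conjectured bound was $\exp(C\|V\|_\infty^{2/3})$, and the best known bound for general potentials was doubly exponential. We prove the bound $\exp(C\|V\|_\infty)$ and show that it is attained in every dimension $n\ge2$. The conjecture therefore fails, even for smooth positive potentials on a flat torus or a Euclidean ball.

## 1. Introduction

Let $M$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$, possibly with boundary, and let $\nu$ be the outward unit normal. We impose Dirichlet conditions throughout. For $V\in L^\infty(M;\mathbb C)$ consider

$$\partial_t^2u-\Delta u+V(x)u=0. \tag{1}$$

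Given a nonempty relatively open set $\omega\subset M$, let $C_{\rm obs}(V,T)$ be the best constant in

$$\|(u,\partial_tu)|_{t=0}\|_{L^2\times H^{-1}}\le C_{\rm obs}(V,T)\,\|u\|_{L^2((0,T)\times\omega)}.$$

By duality, this constant measures the cost of controlling waves from $\omega$.

The pair $(\omega,T)$ satisfies the *geometric control condition* (GCC) if every generalized geodesic meets $\omega$ at some time in $(0,T)$. Whenever GCC is invoked, we make the usual assumption that geodesics have no contact of infinite order with $\partial M$. GCC implies $C_{\rm obs}(0,T)<\infty$; see [RT, BLR] and [LLTT, Theorem 1.8]. By compactness, GCC persists when $T$ is slightly decreased.

### Previous results

Let $R=\|V\|_\infty$ be large.

- Duyckaerts, Zhang and Zuazua [DZZ] proved $C_{\rm obs}\le\exp(CR^{2/3})$ under a multiplier-type condition stronger than GCC. Using Meshkov's example [Me], they showed that the exponent $2/3$ is optimal for systems.
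- Under GCC alone, Dehman and Ervedoza [DE] proved that $C_{\rm obs}$ is bounded in terms of $R$. Laurent and Léautaud [LL, Theorem 1.5] obtained $\exp(\exp(C\sqrt R))$ in general. For real $V$ with $-\Delta+V\ge\delta>0$ they obtained $\exp(C(1+\delta^{-1/2})R)$.
- Immediately after that theorem, [LL] records the **conjecture of Duyckaerts, Zhang and Zuazua** that $\exp(CR^{2/3})$ should hold for all $V\in L^\infty(M)$.
- For positive potentials, Yax [Ya] recently gave the lower bound $\exp(cR^{1/2})$, leaving a gap to $\exp(CR)$.
- Liao, Lü and Zhang [LLZ] showed that observability can fail altogether under GCC for a *time-dependent* potential. This does not decide the time-independent problem, in which the constant is always finite.

### New results

**Theorem 1.** *Suppose that $C_{\rm obs}(0,T_0)<\infty$ and $T>T_0$. There is $C$ such that*

$$C_{\rm obs}(V,T)\le \exp\big(C(1+\|V\|_\infty)\big)\qquad\text{for all }V\in L^\infty(M;\mathbb C).$$

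*In particular, this holds whenever $(\omega,T)$ satisfies GCC.*

Regard $M$ as a domain in a closed connected Riemannian $n$-manifold $\widetilde M$. Call a compact smooth domain $K\subset\widetilde M$, not necessarily connected, *admissible* if:

- $M\not\subset K$;
- $\partial K$ is strictly convex, meaning that its second fundamental form is positive definite;
- the outward normal $n_K$ satisfies $-1<\langle n_K,\nu\rangle<0$ on $\partial K\cap\partial M$.

**Theorem 2.** *Let $K$ be admissible. There is $c>0$ such that, for every large $R$, there are $V\in C^\infty(M)$ with $1\le V\le R$ and a real eigenfunction $\varphi$ of $-\Delta+V$, with eigenvalue comparable to $R^2$, such that*

$$\|\varphi\|_{L^2(M)}=1,\qquad \|\varphi\|_{C^1(K\cap M)}\le e^{-cR}.$$

**Theorem 3.** *For every $M$ and every $T_0>0$ there is a set $\omega$, the intersection of $M$ with finitely many disjoint geodesic balls, such that $(\omega,T_0)$ satisfies GCC and the following holds. For each $T\ge T_0$ there are $c,C>0$ with*

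$$e^{cR}\le\sup_{\|V\|_\infty\le R}C_{\rm obs}(V,T)\le e^{CR}\qquad\text{for all large }R.$$

*The lower bound is attained by smooth potentials $V\ge1$.*

Thus the conjecture is false, however long the observation time, and the optimal exponent under GCC is $1$. We consider interior observation only.

The paper [LL] uses data in $H_0^1\times L^2$ and observation in $L^2(0,T;H^1(\omega))$. Both bounds hold in those norms too. The lower bound follows from the $C^1$ estimate in Theorem 2. For the upper bound, the free estimate and Duhamel's formula bound the data by the observation plus $CR\|u\|_{L^2((0,T)\times M)}$. Theorem 1 and Gronwall's inequality control this last term.

### Method

Our starting point is the work of Burman, Nechita and Oksanen [BNO], which builds on [HI]. In their Carleman identity for $\Delta+k^2$, the wave number drops out of the cross terms. Unique continuation in a convex direction is therefore robust as $k\to\infty$.

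We use this idea in dual form. It allows us to solve the Helmholtz equation near $K$, at polynomial cost, with a solution of size $e^{-ck}$ next to $K$. We then complete such solutions to a global eigenfunction using a potential of size only $O(k)$.

Theorem 1 follows the other main step of [BNO]: apply a conditional stability estimate to a regularized approximate solution, and balance its residual against its a priori norm.

Several auxiliary ideas have precedents. Carleman weights that flatten out appear in [CV, Da]. Time analyticity is deduced from GCC in [JL], and an auxiliary elliptic variable is used in [LR]. Correcting a residual near the zeros of a solution before dividing is classical [Me, AB], and [LLZ] does this for real waves. Separated convex observation sets also occur in [LLZ]. Domains with small Poincaré constant are exploited in [LMNN].

## 2. Two identities

Let $k\ge0$ and $P=\Delta+k^2$. Let $\ell$ and $v$ be smooth and real, with $v$ compactly supported and zero on the boundary. Write $e^\ell Pe^{-\ell}=S+A$, where

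$$Sv=\Delta v+(k^2+|\nabla\ell|^2)v,\qquad Av=-2\langle\nabla\ell,\nabla v\rangle-(\Delta\ell)v.$$

Integrating [BNO, Lemma 1] with $\sigma=\Delta\ell$, or integrating $2(Sv,Av)$ by parts, gives

$$\begin{aligned}\|e^\ell Pe^{-\ell}v\|^2={}&\|Sv\|^2+\|Av\|^2+4\int D^2\ell(\nabla v,\nabla v)\\&+\int\big(4D^2\ell(\nabla\ell,\nabla\ell)-\Delta^2\ell\big)v^2-2\int_{\partial}\partial_\nu\ell\,(\partial_\nu v)^2.\end{aligned}\tag{2}$$

For any smooth real $m$, integration by parts also gives

$$\int m|\nabla v|^2=\int\Big(m(k^2+|\nabla\ell|^2)+\tfrac12\Delta m\Big)v^2-\int m\,v\,Sv. \tag{3}$$

## 3. Proof of Theorem 1

Put $\mu=1+\|V\|_\infty$. Constants in this section do not depend on $V$.

### 3.1. Conditional stability

Let $Q=(-3,3)\times M$ and $Q_\omega=(-3,3)\times\omega$, with variables $(s,x)$. The following estimate is of a standard type.

**Lemma 4.** *There are $c,C,\tau_0>0$ such that, for $\tau\ge\tau_0\mu^{2/3}$ and $U\in H^2(Q)$ vanishing on $(-3,3)\times\partial M$,*

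$$\begin{aligned}\|U(0,\cdot)\|_{L^2(M)}\le{}& e^{C\tau}\big(\|(\partial_s^2+\Delta-V)U\|_{L^2(Q)}+\|U\|_{L^2(Q_\omega)}\big)\\&+Ce^{-c\tau}\big(\|U\|_{L^2(Q)}+\|\partial_sU\|_{L^2(Q)}\big).\end{aligned}$$

*Proof.* Choose a smooth $\psi:M\to[0,1]$ with all its critical points in $\omega$ and with $\partial_\nu\psi<0$ on $\partial M$. It is obtained by moving the critical points of a Morse function, as in [FI, Lemma 1.1]. Put $\Psi=\psi-s^2$, $\Phi=e^{\lambda\Psi}$ and $\ell=\tau\Phi$, with $\lambda,\tau\ge1$. Then

$$D^2\Phi\ge\Phi(\lambda^2d\Psi\otimes d\Psi-C_0\lambda\,\mathrm{Id}).$$

Apply (2) and (3) on $Q$ with $k=0$. The boundary term in (2) is nonnegative. Taking $m=4C_0\lambda\tau\Phi$ in (3) gives

$$4C_0\lambda\tau\int\Phi|\nabla v|^2\le C\lambda^3\tau^3\int\Phi^3v^2+\|Sv\|^2+C_\lambda\tau^2\|v\|^2.$$

Hence

$$\|e^\ell(\partial_s^2+\Delta)e^{-\ell}v\|^2\ge\tau^3\int\Phi^3\big(4\lambda^4|\nabla\Psi|^4-C\lambda^3\big)v^2-C_\lambda\tau^2\|v\|^2.$$

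Outside $Q_\omega$, $|\nabla\Psi|$ is bounded below. Fix $\lambda$ large. For large $\tau$ we obtain

$$\tau^3\|v\|^2\le C\|e^\ell(\partial_s^2+\Delta)e^{-\ell}v\|^2+C\tau^3\|v\|^2_{L^2(Q_\omega)}.$$

This extends to complex $H^2$ functions. For $\tau\ge\tau_0\mu^{2/3}$ we may replace $\Delta$ by $\Delta-V$ and absorb the error.

Take $v=e^\ell\chi(s)U$, where $\chi\in C_c^\infty(-3,3)$ equals $1$ on $[-2,2]$. We have $\Psi\ge-1$ for $|s|\le1$, and $\Psi\le-3$ on $\operatorname{supp}\chi'$. This proves the stated inequality with $\|U\|_{L^2((-1,1)\times M)}$ on the left. To finish, use

$$\|U(0,\cdot)\|_{L^2(M)}\le\sigma^{-1/2}\|U\|_{L^2((0,\sigma)\times M)}+\sigma^{1/2}\|\partial_sU\|_{L^2(Q)}$$

with $\sigma=e^{-c\tau}$, and rename the constants. ∎

### 3.2. Regularization in time

Write $\|\cdot\|$ and $\|\cdot\|_\omega$ for the $L^2$ norms on $(0,T_0)\times M$ and $(0,T_0)\times\omega$. Smooth vectors of the wave group are dense. It therefore suffices to treat solutions of (1) in $C^\infty(\mathbb R;H^2\cap H_0^1)$.

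Let $y$ be such a solution, and let $y^0$ be the free wave with the same initial data. Duhamel's formula gives

$$\|y-y^0\|+\|\partial_t(y-y^0)\|\le C\mu\|y\|.$$

Applying free observability to $y^0$ and to $\partial_ty^0$ yields

$$\|(y,\partial_ty)|_{t=0}\|_{L^2\times H^{-1}}\le C\mu\|y\|, \tag{4}$$

$$\|\partial_ty\|\le C_1\mu\|y\|+C_1\|\partial_ty\|_\omega. \tag{5}$$

Fix a solution $u$ and put $\mathcal O=\|u\|_{L^2((0,T)\times\omega)}$. By (4) and Gronwall's inequality,

$$\|u\|_{L^2((0,T)\times M)}\le e^{C\mu}\|u\|. \tag{6}$$

Let $N$ be an even integer, and set $h=(T-T_0)/(2N)$ and $D=h\partial_t$. Define

$$J_0y(t)=\int_0^1y(t+hs)\,ds,\qquad J_1y(t)=\int_0^1(1-s)y(t+hs)\,ds.$$

These operators commute and preserve solutions of (1). They satisfy

$$DJ_0y(t)=y(t+h)-y(t),\qquad J_0-DJ_1=\mathrm{Id}.$$

Thus each of $J_0,J_1,DJ_0,DJ_1$ integrates translates of $y$ against a measure on $[0,h]$ of total variation at most $2$.

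Expanding $u=(J_0-DJ_1)^{2N}u$ gives $u=v+D^Nz$, where

$$v=\sum_{i=N}^{2N}\binom{2N}{i}J_0^i(-DJ_1)^{2N-i}u,\qquad z=\sum_{i=0}^{N-1}\binom{2N}{i}J_0^i(-J_1)^N(-DJ_1)^{N-i}u.$$

Each product has $2N$ factors, at least $N$ of which carry no derivative. So for $y\in\{v,z\}$ and $0\le j\le N$, the function $D^jy$ is an integral of translates of $u$ against a measure on $[0,T-T_0]$ of total variation at most $16^N$. Together with (6), this gives

$$\|D^jy\|_\omega\le16^N\mathcal O,\qquad \|z\|\le16^Ne^{C\mu}\|u\|. \tag{7}$$

Assume $N/\mu$ is so large that $\theta:=C_1\mu h\le1/32$. Iterating (5) gives

$$\|D^jy\|\le\theta^j\|y\|+2C_116^N\mathcal O,\qquad y\in\{v,z\},\quad 0\le j\le N. \tag{8}$$

In particular, $\|u-v\|\le2^{-N}e^{C\mu}\|u\|+2C_116^N\mathcal O$. If $N/\mu$ is large enough, it follows that

$$\|u\|\le2\|v\|+e^{CN}\mathcal O. \tag{9}$$

### 3.3. An approximate elliptic solution

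For $t\in(0,T_0)$ define

$$U(t;s,x)=\sum_{j=0}^{N/2-1}\frac{(-1)^js^{2j}}{(2j)!}\,\partial_t^{2j}v(t,x).$$

Then $U|_{s=0}=v$. Since $(\Delta-V)v=\partial_t^2v$, the residual telescopes:

$$(\partial_s^2+\Delta-V)U=\pm\frac{s^{N-2}}{(N-2)!}\,\partial_t^Nv.$$

Recall that $\theta/h=C_1\mu$ and $1/h\le CN$, and note that $3^{N-2}/(N-2)!\le2\cdot4^N/N!$. Taking $L^2$ norms in $t$ as well, (7) and (8) give

$$\begin{aligned}\|U\|_{L^2((0,T_0)\times Q)}+\|\partial_sU\|_{L^2((0,T_0)\times Q)}&\le Ce^{4C_1\mu}\|v\|+e^{CN}\mathcal O,\\ \|U\|_{L^2((0,T_0)\times Q_\omega)}&\le e^{CN}\mathcal O,\\ \|(\partial_s^2+\Delta-V)U\|_{L^2((0,T_0)\times Q)}&\le C(4eC_1\mu/N)^N\|v\|+e^{CN}\mathcal O.\end{aligned}$$

Lemma 4 now yields

$$\|v\|\le C\Big[e^{-c\tau+4C_1\mu}+e^{C\tau}(4eC_1\mu/N)^N\Big]\|v\|+e^{C(\tau+N)}\mathcal O.$$

First choose $\tau=C_2\mu$ with $C_2$ large. Then choose an even $N\in[C_3\mu,C_3\mu+2]$ with $C_3$ large. The coefficient of $\|v\|$ on the right becomes at most $1/2$, so $\|v\|\le e^{C\mu}\mathcal O$. With (9) and (4), this proves Theorem 1. ∎

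## 4. Solving the Helmholtz equation near a convex set

Let $K$ be admissible and put $r=\operatorname{dist}(\cdot,K)$. There are $\kappa,c_0>0$ such that, for all small $\delta>0$, the function $r$ is smooth with bounded derivatives on $\{0<r\le8\delta\}$ and satisfies there

$$D^2r\ge\kappa(\mathrm{Id}-dr\otimes dr),\qquad -1+c_0\le\partial_\nu r\le-c_0\ \text{ on }\partial M. \tag{10}$$

Fix $\delta<1$ so small that $M\cap\{r>8\delta\}\ne\emptyset$ and the construction in Lemma 6 applies. Set

$$\Omega=M\cap\{0<r<6\delta\},\qquad X=M\cap\{r\ge2\delta\}.$$

From now on $k$ is large, $P=\Delta+k^2$, and constants are independent of $k$.

**Proposition 5.** *Let $f\in C^\infty(M)$ be real and supported in $\{r\ge\delta\}$. There is a real $w\in C^\infty(\Omega)$, vanishing on $\partial M\cap\Omega$, such that $Pw=f$ in $\Omega$ and*

$$\|w\|_{L^2(\Omega)}\le k^{50}\|f\|_{L^2(\Omega)},\qquad \|w\|_{L^2(\Omega\cap\{r<\delta/4\})}\le e^{-ck}\|f\|_{L^2(\Omega)}.$$

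*Proof.* **The weight.** Put $\varepsilon=\sqrt{\kappa/8}$ and $\Lambda=(2/\delta)\log k$, and define

$$m(r)=4\Lambda+\frac{\varepsilon k}{\Lambda}\log\big(1+e^{\Lambda(\delta/2-r)}\big),\qquad \ell=\int_\delta^rm(s)\,ds.$$

The function $G(x)=\log(1+e^x)$ satisfies $0<G'\le1$ and $|G^{(j)}|\le G$ for $j=1,2,3$. Hence, on $\Omega$,

$$4\Lambda\le m\le2\varepsilon k,\qquad |m'|\le\varepsilon k,\qquad |m^{(j)}|\le\Lambda^jm\quad(j\le3). \tag{11}$$

Moreover $m\le5\Lambda$ for $r\ge\delta$, and $m\ge\varepsilon k(\delta/2-r)$. Therefore

$$\ell\le50\log k\ \text{ on }\Omega,\qquad \ell\ge0\ \text{ for }r\ge\delta,\qquad \ell\le-\frac{\varepsilon\delta^2k}{32}\ \text{ for }r\le\frac\delta4. \tag{12}$$

**The Carleman estimate.** Let $v$ be smooth, real, compactly supported in $\Omega$ and zero on $\partial M$. By (10), the boundary term in (2) is nonnegative. Also

$$\begin{aligned}D^2\ell(\nabla v,\nabla v)&\ge\kappa m|\nabla v|^2-(|m'|+\kappa m)(\partial_rv)^2,\\ D^2\ell(\nabla\ell,\nabla\ell)&=m'm^2,\\ (Av)^2&\ge2m^2(\partial_rv)^2-(\Delta\ell)^2v^2.\end{aligned}$$

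The total coefficient of $(\partial_rv)^2$ is $2m^2-4|m'|-4\kappa m$. By (11), it is nonnegative once $\Lambda\ge\kappa$. Next, (3) gives

$$\|Sv\|^2+4\kappa\int m|\nabla v|^2\ge\int\big(4\kappa k^2m-4\kappa^2m^2-2\kappa|\Delta m|\big)v^2.$$

Thus $\|e^\ell Pe^{-\ell}v\|^2$ is at least

$$\int\Big(4\kappa k^2m-4|m'|m^2-4\kappa^2m^2-2\kappa|\Delta m|-(\Delta\ell)^2-|\Delta^2\ell|\Big)v^2.$$

By (11), $4|m'|m^2\le8\varepsilon^2k^2m=\kappa k^2m$. The last four terms are $O((k\Lambda^2+\Lambda^3)m)=o(k^2m)$. For large $k$ we conclude that

$$\|e^\ell z\|_{L^2}\le\|e^\ell Pz\|_{L^2} \tag{13}$$

for every $z$ in the same class as $v$.

**Duality.** By (12) and (13), the functional $e^\ell Pz\mapsto\int fz$ is well defined and has norm at most $\|f\|_{L^2(\Omega)}$. The Riesz theorem gives $w$ with

$$\|e^{-\ell}w\|_{L^2(\Omega)}\le\|f\|_{L^2(\Omega)},\qquad \int w\,Pz=\int fz$$

for all such $z$. The test functions have arbitrary normal derivative on $\partial M\cap\Omega$, so $w$ is a very weak Dirichlet solution. By local elliptic regularity, $w$ is smooth and vanishes on $\partial M\cap\Omega$. Both bounds follow from (12). ∎

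## 5. An approximate solution with a thin zero set

Fix $L=n+52$. A *term* is a function

$$e^{ik\psi}\sum_{l=0}^Lk^{-l}a_l.$$

Here $\psi$ is a smooth real solution of $|\nabla\psi|=1$ on an open subset of $\widetilde M$, and the $a_l$ are smooth with compact support in that set. None of them depends on $k$. The term is *present* at $x$ if $x$ lies in the support of some $a_l$. Its *direction* there is $\nabla\psi(x)$. Two directions are *parallel* if they agree up to sign.

A *beam* is a term, or a sum of two terms, $b$, such that

$$b|_{\partial M}=0,\qquad \operatorname{supp}b\subset\{r>\delta\},\qquad Pb=O(k^{-L})\ \text{ on }M\cap\{r\le6\delta\}. \tag{14}$$

With $\mathcal T=2\langle\nabla\psi,\nabla\cdot\rangle+\Delta\psi$ we have $P(e^{ik\psi}a)=e^{ik\psi}(ik\mathcal Ta+\Delta a)$. So every term has residual $O(k)$. The residual is $O(k^{-L})$ wherever

$$\mathcal Ta_0=0,\qquad i\mathcal Ta_l=-\Delta a_{l-1}\quad(1\le l\le L). \tag{15}$$

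**Lemma 6.** *Each $p\in X$ has a compact neighbourhood $U$ in $X$ and an infinite family of beams, each with a distinguished term, with the following property. At every $x\in U$, each distinguished term has $a_0(x)\ne0$, and its direction is not parallel to that of any other term of the family present at $x$.*

*Proof.* **A ray.** We first find a short ray $\Gamma\subset X$ through $p$ with both ends in $\operatorname{int}M\cap\{r>6\delta\}$. It will either be an interior geodesic or have exactly one reflection. In the second case, the reflection is neither tangential nor perpendicular, and $p$ lies on the incoming leg, possibly at the reflection point.

If $r(p)>6\delta$, any sufficiently short ray of this kind works. Otherwise, start a geodesic $\gamma$ at $p$ in a unit direction $\xi\perp\nabla r$. By (10),

$$(r\circ\gamma)''\ge\kappa\big(1-((r\circ\gamma)')^2\big).$$

So $r$ increases in both directions from $p$ and reaches $7\delta$ within length $O(\sqrt\delta)$. If this segment misses $\partial M$, it is the required ray.

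If it meets $\partial M$, extend $\nu$ as the gradient of the signed distance to $\partial M$. Replace $\xi$ by the normalized projection of $\nu(p)$ onto $\nabla r(p)^\perp$. By (10), for small $\delta$, the number $\langle\xi,\nu\rangle$ lies in a compact subinterval of $(0,1)$ independent of $p$ and $\delta$. Along a geodesic of length $O(\sqrt\delta)$, the quantity $\langle\gamma',\nu\rangle$ changes by $O(\sqrt\delta)$.

Hence the backward ray stays in the interior, and the forward ray reflects at most once, at an angle bounded away from tangential and perpendicular. The reflection adds $-2\langle\gamma',\nu\rangle\partial_\nu r>0$ to $(r\circ\gamma)'$. So $r$ still increases to $7\delta$ within length $O(\sqrt\delta)$. Stop at interior points where $6\delta<r<7\delta$.

**The beams.** Fix $d_0>0$, independent of $\delta$ and much smaller than the convexity radius of $\widetilde M$. Extend the incoming geodesic in $\widetilde M$ to the point $q_0$ at distance $d_0$ behind $p$. Let $\sigma$ be a very short geodesic arc through $q_0$, perpendicular to that geodesic. For $q\in\sigma$ put $\psi_q=\operatorname{dist}(q,\cdot)$.

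Solve (15) with initial data on $\{\psi_q=\psi_q(p)\}$. There we take $a_l=0$ for $l\ge1$, and we take $a_0$ to be the restriction of a fixed bump function with very small support, equal to $1$ near $p$. The amplitudes are supported in a thin tube about the incoming geodesic. On a neighbourhood of $p$ independent of $q$, we have $a_0\ne0$. This is the distinguished term.

If $\Gamma$ reflects, add a second term. Its phase and amplitudes solve the eikonal equation and (15) with boundary data

$$\psi_q^-=\psi_q,\qquad \partial_\nu\psi_q^-=-\partial_\nu\psi_q,\qquad a_l^-=-a_l\qquad\text{on }\partial M.$$

These Cauchy problems are noncharacteristic. They are solvable on a neighbourhood of the reflection point whose size depends only on the geometry, on $d_0$ and on the angle bounds. This neighbourhood contains $\Gamma$ if $\delta$ is small or, when $r(p)>6\delta$, if $\Gamma$ is chosen short.

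Cut off the amplitudes near the two ends of $\Gamma$, and also where the tubes have left $M$. For thin enough tubes, (14) holds.

**The directions.** Suppose $\nabla\psi_q(x)$ and $\nabla\psi_{q'}(x)$ are parallel, with $q\ne q'$. Then $x,q,q'$ lie on one geodesic in a strongly convex ball, and this geodesic extends $\sigma$. That is impossible for $x$ near $p$.

Finally, the directions of the distinguished and reflected terms are close to the incoming and outgoing directions at the reflection point, respectively. By the angle bounds, these two directions are uniformly nonparallel. ∎

**Lemma 7.** *There is a function $u_0$, the real part of a fixed finite linear combination of beams, with the following property. For every $\gamma>0$ there is $\eta>0$ such that, for all large $k$ and all $x\in X$,*

$$\operatorname{vol}\big(\{|u_0|<\eta\}\cap B(x,2/k)\big)\le\gamma k^{-n}. \tag{16}$$

*Proof.* Cover $X$ by neighbourhoods $U_1,\dots,U_J$ from Lemma 6. From the $j$th family select a set $\mathcal B_j$ of $3^j$ beams. For a small fixed $\beta>0$ put

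$$u_0=\operatorname{Re}\sum_{j=1}^J\beta^j\sum_{b\in\mathcal B_j}b.$$

Index the terms in this sum by $\alpha$. Let $c_\alpha$ be their leading amplitudes, including the factors $\beta^j$. Uniformly for $x\in X$ and $|y|\le2$,

$$u_0(\exp_x(y/k))=\Pi(y)+O(1/k),\qquad \Pi(y)=\operatorname{Re}\sum_\alpha c_\alpha(x)e^{it_\alpha}e^{i\langle\nabla\psi_\alpha(x),y\rangle},$$

where $t_\alpha=k\psi_\alpha(x)$.

We claim that $\Pi\not\equiv0$ for all $x\in X$ and all real values of the $t_\alpha$. Let $x\in U_j$. The sets $\mathcal B_1,\dots,\mathcal B_{j-1}$ contain at most $2(3+\dots+3^{j-1})<3^j$ terms. The $3^j$ distinguished directions from $\mathcal B_j$ are pairwise nonparallel. So one of them, say $\xi$, is not parallel to the direction of any other term from $\mathcal B_1,\dots,\mathcal B_j$ present at $x$. The coefficient of $e^{i\langle\xi,y\rangle}$ in $\Pi$ then has modulus at least $c\beta^j-C\beta^{j+1}$. This is positive for small $\beta$, which proves the claim.

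As $x$, an orthonormal frame at $x$ and the $t_\alpha$ vary, the functions $\Pi$ form a compact subset of $C(\{|y|\le2\})$. Each is real analytic and nonzero, so its zero set has measure zero. If $\Pi_i\to\Pi$ and $\eta_i\to0$, then

$$\{|\Pi_i|\le2\eta_i\}\subset\{|\Pi|\le2\eta_i+\|\Pi_i-\Pi\|_\infty\},$$

and the measure of the right side tends to zero. Hence the measure of $\{|y|\le2:|\Pi(y)|\le2\eta\}$ tends to zero with $\eta$, uniformly in $\Pi$. Rescaling gives (16). ∎

Define the open set

$$\mathcal N=\{x\in\operatorname{int}M:\ r(x)>2\delta,\ |u_0(x)|<\eta\}.$$

Let $w\in H_0^1(\mathcal N)$, extended by zero, and fix a Sobolev exponent $p>2$. On each ball $B=B(x,2/k)$ with $x\in X$, Hölder's inequality, (16) and the rescaled Sobolev inequality give

$$\int_Bw^2\le C\gamma^{1-2/p}\int_B\big(w^2+k^{-2}|\nabla w|^2\big).$$

Sum over a cover of $X$ with bounded overlap. We now fix $\gamma$, and with it $\eta$, so small that

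$$\|\nabla w\|_{L^2}^2\ge4k^2\|w\|_{L^2}^2\qquad\text{for all }w\in H_0^1(\mathcal N). \tag{17}$$

Applying (16) to one ball inside $X$, we may also assume

$$\operatorname{vol}\big(M\cap\{|u_0|\ge\eta\}\big)\ge ck^{-n}. \tag{18}$$

## 6. Proof of Theorem 2

We use the standard local elliptic estimate at scale $1/k$. Fix $\rho>0$, let $x\in M$, and put $B=B(x,\rho/k)\cap M$. If $w$ is smooth on $B$ and vanishes on $B\cap\partial M$, then

$$|w(x)|+k^{-1}|\nabla w(x)|\le C_\rho\big(k^{n/2}\|w\|_{L^2(B)}+k^{-2}\|Pw\|_{L^\infty(B)}\big). \tag{19}$$

Put $f=Pu_0$. It is supported in $\{r>\delta\}$. It is $O(k)$ on $M$ and $O(k^{-L})$ on $\Omega$. We correct $u_0$ three times. Each correction is real and smooth and vanishes on $\partial M$.

**Step 1: removing the residual near $K$.** Let $w_1$ solve $Pw_1=-f$ in $\Omega$, as in Proposition 5. Let $\chi_1=\chi_1(r)$ be a cutoff compactly supported in $(0,6\delta)$ and equal to $1$ on $[\delta/8,5\delta]$. By (19) and the choice of $L$,

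$$|w_1|+k^{-1}|\nabla w_1|\le Ck^{-2}\qquad\text{on }\operatorname{supp}\chi_1.$$

On the part of this support where $r\le\delta/8$, the bound improves to $Ce^{-ck}$. Thus $u_1=u_0+\chi_1w_1$ satisfies

$$Pu_1=(1-\chi_1)f+[\Delta,\chi_1]w_1=f_1+e_1,$$

where $f_1$ and $e_1$ are smooth and

$$\operatorname{supp}f_1\subset\{r\ge5\delta\},\qquad |f_1|\le Ck,\qquad |e_1|\le Ce^{-ck}.$$

**Step 2: moving the residual away from the zeros.** By (17) and the Lax–Milgram theorem, there is $w_2\in H_0^1(\mathcal N)$ with $Pw_2=-f_1$ in $\mathcal N$.

Fix $x\in M$ and put $g=-k\operatorname{dist}(x,\cdot)$. Testing the equation with $e^{2g}w_2$ gives

$$\int|\nabla(e^gw_2)|^2-\int(k^2+|\nabla g|^2)e^{2g}w_2^2=\int e^{2g}f_1w_2.$$

By (17), the left side is at least $2k^2\|e^gw_2\|_{L^2}^2$. Consequently

$$\|e^gw_2\|_{L^2}\le\frac{\|e^gf_1\|_{L^2}}{2k^2}\le Ck^{-1-n/2}e^{-k\operatorname{dist}(x,\operatorname{supp}f_1)/2}. \tag{20}$$

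Suppose that $r(x)\ge3\delta$ and $|u_0(x)|\le\eta/2$. Since $|\nabla u_0|\le Ck$, there is a fixed $\rho>0$ with $B(x,\rho/k)\cap\operatorname{int}M\subset\mathcal N$. In this ball, $w_2$ is smooth up to $\partial M$ and vanishes on $\partial M$. At all such $x$, (19) and (20) give

$$|w_2(x)|+k^{-1}|\nabla w_2(x)|\le\begin{cases}C/k&\text{always},\\ Ce^{-ck}&\text{if }r(x)\le4\delta.\end{cases} \tag{21}$$

Choose $\zeta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$, and put $Z=\zeta(u_0/\eta)$. Then $|\nabla Z|\le Ck$ and $|\Delta Z|\le Ck^2$. Let $\chi_2(r)$ be a cutoff equal to $0$ for $r\le3\delta$ and to $1$ for $r\ge4\delta$.

The function $u_2=u_1+\chi_2Zw_2$ is smooth on $M$. It satisfies $Pu_2=F+e_1+e_2$, where

$$F=(1-Z)f_1+\chi_2[\Delta,Z]w_2,\qquad e_2=[\Delta,\chi_2](Zw_2).$$

By (21) and the choice of $Z$,

$$|F|\le Ck,\qquad \operatorname{supp}F\subset\{|u_0|\ge\eta/4\},\qquad |e_2|\le Ce^{-ck}. \tag{22}$$

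**Step 3: removing the exponentially small errors.** Restrict $k$ so that

$$\operatorname{dist}\big(k^2,\operatorname{spec}(-\Delta)\big)\ge k^{-n-1}. \tag{23}$$

There are $O(E^{n/2})$ eigenvalues below $E+2$. Hence every interval $[E,E+1]$ with $E$ large contains such a value $k^2$.

Let $w_3$ be the Dirichlet solution of $Pw_3=-e_1-e_2$ on $M$. By (23) and (19), $\|w_3\|_{C^1(M)}\le Ce^{-ck}$, after decreasing $c$. The function $\varphi=u_2+w_3$ satisfies

$$P\varphi=F,\qquad \|\varphi-u_0\|_{L^\infty(M)}\le C/k.$$

**Conclusion.** By (22), $|\varphi|\ge\eta/8$ on $\operatorname{supp}F$ for large $k$. Therefore $W=F/\varphi$, extended by zero, is smooth and real, and

$$(-\Delta+W)\varphi=k^2\varphi,\qquad \|W\|_\infty\le C_*k.$$

Since $u_2$ vanishes near $K\cap M$, we have $\|\varphi\|_{C^1(K\cap M)}\le Ce^{-ck}$. By (18), $\|\varphi\|_{L^2(M)}\ge ck^{-n/2}$.

Given a large $R$, choose $k\in[R/(8C_*),R/(4C_*)]$ satisfying (23), and put $V=W+R/2$. Then $1\le V\le R$, and $\varphi$ is an eigenfunction of $-\Delta+V$ with eigenvalue $k^2+R/2$. Normalizing $\varphi$ proves Theorem 2. ∎

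## 7. Proof of Theorem 3

It remains to find an admissible set whose interior satisfies GCC.

**Lemma 8.** *Let $Y$ be a closed Riemannian manifold of positive dimension, and let $a>0$. For every small $\rho>0$ there is a finite set $\mathcal Z\subset Y$, with mutual distances greater than $10\rho$, such that every geodesic segment of length $a$ passes at distance less than $\rho$ from $\mathcal Z$.*

*Proof.* We may assume that $a$ is less than the injectivity radius. Take a maximal $\rho/2$-separated set, and mark its points independently with probability $1/2$. Let $\mathcal Z$ consist of the marked points having no other marked point within distance $10\rho$.

Each point has a bounded number of such neighbours. It therefore belongs to $\mathcal Z$ with probability at least some $p_0>0$ independent of $\rho$. These events are jointly independent for points at mutual distances greater than $20\rho$.

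On a given segment, choose $\lfloor a/(25\rho)\rfloor$ points spaced by $25\rho$. Choose a point of the net within $\rho/2$ of each. The probability that none of these net points lies in $\mathcal Z$ is at most $e^{-c/\rho}$.

There is a family of $O(\rho^{1-2\dim Y})$ segments such that every segment is at uniform distance less than $\rho/2$ from one of them. A union bound over this family completes the proof. ∎

Put $a=T_0/2$. We construct an admissible union $K$ of disjoint closed balls whose interior meets every generalized geodesic of length $a$.

If $\partial M=\emptyset$, apply Lemma 8 to $M$ and take the closed balls of radius $\rho$ about $\mathcal Z$.

Suppose now that $\partial M\ne\emptyset$. We use two standard facts about generalized geodesics [Hö, §24.3]. Those of a fixed length form a compact family under uniform convergence. One that is contained in $\partial M$ is a geodesic of $\partial M$.

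**Balls at the boundary.** Apply Lemma 8 to $\partial M$, and put

$$K'=\bigcup_{z\in\mathcal Z}\overline B\big(\exp_z(\rho\nu),3\rho\big).$$

For small $\rho$, the centres are more than $7\rho$ apart, and the balls are disjoint and strictly convex. On $\partial K'\cap\partial M$ we have $\langle n_{K'},\nu\rangle=-\frac13+O(\rho)$. Every geodesic of $\partial M$ of length $a$ meets $\operatorname{int}K'$.

We claim that there is $d\in(0,a/2)$ such that every generalized geodesic of length $a$ missing $\operatorname{int}K'$ has a point at distance at least $3d$ from $\partial M\cup K'$. Otherwise, a limit of counterexamples would miss $\operatorname{int}K'$ and lie in $\partial M\cup\partial K'$. By strict convexity, no interior geodesic arc lies in $\partial K'$. The limit would thus be a geodesic of $\partial M$ missing $\operatorname{int}K'$, a contradiction.

Each generalized geodesic of length $a$ missing $\operatorname{int}K'$ therefore contains an ordinary geodesic segment of length $d$ at distance at least $2d$ from $\partial M\cup K'$.

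**Balls in the interior.** Apply Lemma 8 to $\widetilde M$ with length $d$ and a small radius $\rho'<d/2$. Keep the resulting points that lie in $M$ at distance at least $d$ from $\partial M\cup K'$. Let $K$ be the union of $K'$ and the closed balls of radius $\rho'$ about these points. All the balls are disjoint, and $\operatorname{int}K$ meets every generalized geodesic of length $a$.

In both cases $M\not\subset K$, since $M$ is connected and the balls are small and disjoint. So $K$ is admissible, and $\omega=M\cap\operatorname{int}K$ satisfies GCC in time $T_0$.

The upper bound in Theorem 3 is Theorem 1. For the lower bound, take $V$ and $\varphi$ from Theorem 2, and let $E$ be the eigenvalue. The solution $u=\cos(\sqrt E\,t)\varphi$ of (1) has initial norm $1$ and satisfies

$$\|u\|_{L^2((0,T)\times\omega)}\le\big(T\operatorname{vol}M\big)^{1/2}e^{-cR}.$$

Hence $C_{\rm obs}(V,T)\ge(T\operatorname{vol}M)^{-1/2}e^{cR}$. ∎
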